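\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\one}{\mathbf{1}}
\newcommand{\proof}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}

\begin{document}

\begin{center}
{\Large\bf Mild Solutions of the Navier--Stokes Equations in Critical Lebesgue Spaces:\\[1mm]
Non-Uniqueness in Two Dimensions and Uniqueness in Three}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.} We prove that every square-integrable, divergence-free initial condition on the plane or on the two-dimensional torus gives rise to infinitely many mild solutions of the Navier--Stokes equations in $C([0,T];L^2)$. From the zero initial condition we obtain non-zero solutions that are continuous in every Lorentz space $L^{2,q}$ with $q>1$. This is optimal, since we also prove uniqueness in $L^\infty(0,T;L^{2,1}(\R^2))$. In three dimensions we prove uniqueness in $L^\infty(0,T;L^3(\R^3))$, with no energy inequality and no continuity in time assumed. Together with a theorem of Lions and Masmoudi, this shows that $L^\infty(0,T;L^d(\R^d))$ is a uniqueness class if and only if $d\ge3$.
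\bigskip

\noindent{\bf AMS Subject Classification}\\
{\sl Primary}: 35Q30, 35A02.\\
{\sl Secondary}: 76D03, 76D05, 35K08.

\section{Introduction and Outline}

The theory of the incompressible Navier--Stokes equations has grown along two lines. The first was opened by Leray \cite{leray} and rests on the energy inequality. In two space dimensions it gives a unique global solution in $L^\infty(L^2)\cap L^2(H^1)$ (see \cite{lp}, \cite{temam}). The second rests on Duhamel's formula and leads to mild solutions (\cite{fjr}, \cite{kato}; see \cite{lr} for a full account). Its natural setting is $L^d(\R^d)$, the Lebesgue space left invariant by the scaling of the equations. Kato's construction in that space uses an auxiliary norm, so it does not tell whether there are other solutions with values in $L^d$.

Furioli, Lemari\'e-Rieusset and Terraneo \cite{flrt} proved uniqueness in $C([0,T];L^3(\R^3))$. Other proofs and extensions, valid for $d\ge3$, are due to Meyer \cite{meyer}, Monniaux \cite{monniaux}, and Lions and Masmoudi \cite{lm}. The last authors also obtained uniqueness in $L^\infty(0,T;L^d)$ for $d\ge4$. For $d=3$ the corresponding results of \cite{ks} and \cite{ess} concern solutions of the energy class, and to our knowledge the case of general mild solutions has remained open. For $d=2$ the arguments just quoted break down even in $C([0,T];L^2)$, because the nonlinear term is then merely integrable.

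In the opposite direction, Buckmaster and Vicol \cite{bv} constructed non-unique solutions in $C([0,T];L^2(\T^3))$, a supercritical class. On $\T^2$, Cheskidov and Luo proved non-uniqueness in $L^p(L^\infty)$ \cite{cl1} and in $C([0,T];L^p)$ \cite{cl2}, for every $p<2$. Non-uniqueness has also been established in critical classes larger than those built on $L^d$, of $BMO^{-1}$ or Besov type (\cite{cp}, \cite{cdp}, \cite{fujii}). We know of no construction that reaches planar flows of bounded kinetic energy.

The relation between variational and mild solutions was studied by Sanz-Sol\'e and Vuillermot \cite{sv} for parabolic equations driven by a fractional noise. They use the backward propagator as a test function to turn variational solutions into mild ones. From then on they handle the equation through pointwise bounds on Green's function and on its increments, and they reduce the identity of the two notions of solution to uniqueness among mild solutions. In Lemma \ref{l2} we apply the same test-function argument to the Navier--Stokes equations, for which the equivalence of the weak and mild formulations goes back to \cite{fjr}.

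In this article we settle the two remaining dimensions. In three dimensions the mild solution is unique. In two dimensions it is not, and most mild solutions that we construct are far from the variational one. The construction takes place entirely in the mild formulation: each perturbation is a Green potential, and the bounds on the increments of Green's function show that these potentials decouple.
\medskip

We now fix the notation. Functions on $\T^2=\R^2/\mathbb{Z}^2$ are identified with periodic functions on $\R^2$. We write $(a\otimes b)_{ij}=a_ib_j$, $(\dv F)_i=\sum_j\partial_jF_{ij}$ and $F:\nabla\psi=\sum_{i,j}F_{ij}\partial_j\psi_i$. Matrices carry the operator norm. If $F$ is a symmetric $2\times2$ matrix, its trace-free part $F^\circ$ satisfies $|F^\circ|\le|F|$. The norms of $L^p(D)$ and $L^\infty(0,T;L^p(D))$ are $\|\cdot\|_p$ and $\tn{\cdot}_p$. For $1\le q\le2$ we set
\begin{equation}\label{lorentz}
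\|f\|_{2,q}^q:=q\int_0^\infty\lambda^{q-1}\,|\{x\in D:|f(x)|>\lambda\}|^{q/2}\,d\lambda .
\end{equation}
This defines a norm on the Lorentz space $L^{2,q}(D)$, and $L^{2,1}\subset L^{2,q}\subset L^{2,2}=L^2$. We write $\|\cdot\|_{p,\infty}$ for a norm on weak $L^p$, $p>1$ (see \cite{bs} for these spaces). For a space-time point $z=(t,x)$ we put $|z|:=|x|+|t|^{1/2}$.

Given $T\in(0,\infty)$, we consider the problem
\begin{align}
\partial_tu-\Delta u+\dv(u\otimes u)+\nabla P&=\dv R,\qquad (t,x)\in(0,T]\times D,\nonumber\\
\dv u=0,\qquad u(0,\cdot)&=\varphi. \label{ns}
\end{align}
Our results are about the case $R=0$. The \emph{stress} $R$ is an auxiliary forcing, used only when $d=2$. The hypotheses are the following.
\begin{description}
\item{(D)} The domain $D$ is $\R^2$, $\T^2$ or $\R^3$, and $d$ is its dimension.
\item{(I)} The initial condition $\varphi\in L^d(D)$ is divergence-free.
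\item{(R)} The matrix field $R$ is symmetric and is a limit, in the norm $\tn{\cdot}_1$, of bounded measurable symmetric fields with compact support in $[0,T]\times D$.
\end{description}
The fields satisfying (R) form a vector space. It is stable under $R\mapsto R^\circ$ and contains every symmetric field of $C([0,T];L^1(D))$.
\medskip

Section \ref{s2} contains the definitions, the main theorem, and a discussion of its scope and of the origin of the methods. All proofs are in Section \ref{s3}.

\section{Statement and Discussion of the Results}\label{s2}

Hypotheses (D) and (I) are in force from now on.

\begin{definition}\label{d1}
A divergence-free field $u\in L^\infty(0,T;L^d(D))$ is a \emph{weak solution} to (\ref{ns}) with $R=0$ if
\begin{equation}\label{weak}
\int_D\varphi\cdot\psi(0)\,dx+\int_0^T\!\!\int_D\big(u\cdot(\partial_t\psi+\Delta\psi)+u\otimes u:\nabla\psi\big)\,dx\,dt=0
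\end{equation}
for every divergence-free $\psi\in C_c^\infty([0,T)\times D)$. It is a \emph{variational solution} if, in addition, $u\in L^\infty(0,T;L^2(D))\cap L^2(0,T;H^1(D))$.
\end{definition}

When $d=2$ there is exactly one variational solution $u_V$. It belongs to $C([0,T];L^2(D))$ and is bounded on $[s,T]\times D$ for every $s>0$ (see \cite{lp}, \cite{temam}, \cite{lr}).

Let $\mathbb{P}$ be Leray's projection. Let $G(t,\cdot)$ be the convolution kernel of $e^{t\Delta}\mathbb{P}\dv$ on $\R^d$ for $t>0$, and put $G=0$ for $t\le0$. This Green's function satisfies $G(t,x)=t^{-(d+1)/2}G(1,t^{-1/2}x)$, commutes with orthogonal transformations, and obeys Oseen's estimates
\begin{equation}\label{oseen}
|\partial_x^\mu\partial_t^\nu G(z)|\le c_{\mu,\nu}\,|z|^{-d-1-|\mu|-2\nu},\qquad t>0
\end{equation}
(see \cite{lr}, Chapter 11). For a matrix field $F$, periodic or not, we define
\[
\G F(t,x):=\int_0^t\!\!\int_{\R^d}G(t-s,x-y)F(s,y)\,dy\,ds .
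\]
The field $\G F$ is divergence-free and vanishes at $t=0$. It is zero when $F$ is a scalar multiple of the identity at each point. In particular $\G F=\G(F^\circ)$ when $d=2$.

\begin{definition}\label{d2}
A field $u\in L^\infty(0,T;L^d(D))$ is a \emph{mild solution with stress $R$} if
\begin{equation}\label{mild}
u(t)=e^{t\Delta}\varphi+\G(R-u\otimes u)(t)\qquad\text{for every }t\in[0,T].
\end{equation}
When no stress is mentioned, it is understood that $R=0$.
\end{definition}

By Lemma \ref{l2} below, weak and mild solutions are the same objects. Our main result is the following.

\begin{theorem}\label{t1}
Assume (D) and (I).
\begin{description}
\item{(a)} Let $d=2$, let $R$ satisfy (R), and let $U\in C([0,T];L^2(D))$ be a mild solution with stress $R$. For every $\varepsilon>0$ there is a mild solution $u\in C([0,T];L^2(D))$, with zero stress and the same initial condition, such that
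\[
\tn{u-U}_1\le\varepsilon,\qquad \tn{u-U}_2\le c\,\tn{R}_1^{1/2},
\]
where $c$ is an absolute constant. Moreover, $u-U\in C([0,T];L^{2,q}(D))$ for every $q\in(1,2]$.

\item{(b)} Let $d=2$. For every $\varphi$ there are infinitely many mild solutions in $C([0,T];L^2(D))$. For $\varphi=0$, infinitely many of them belong to $C([0,T];L^{2,q}(D))$ for every $q\in(1,2]$.

\item{(c)} Let $X=L^3(\R^3)$ or $X=L^{2,1}(\R^2)$. Every mild solution in $L^\infty(0,T;X)$ belongs to $C([0,T];X)$, and two such solutions with the same initial condition coincide.
\end{description}
\end{theorem}

\noindent{\bf Remarks}
\begin{enumerate}
\item Statements (b) and (c), together with \cite{lm}, show that $L^\infty(0,T;L^d(\R^d))$ is a uniqueness class if and only if $d\ge3$. The same holds for $C([0,T];L^d(\R^d))$. For $1\le q\le2$, the space $L^\infty(0,T;L^{2,q}(\R^2))$ is a uniqueness class if and only if $q=1$.

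\item Uniqueness in $C([0,T];L^2(\T^2))$ is sometimes quoted as the case $d=2$ of the theorem of \cite{flrt} and \cite{lm}, notably in \cite{cl1} and \cite{cl2}. Statement (b) shows that this extension is false. The constructions of \cite{cl1} and \cite{cl2} are not affected.

The known proofs fail in the plane for the following reason. Meyer's argument needs $L^d\cdot L^{d,\infty}\subset L^1_{\rm loc}$. The duality argument needs the gradient of the dual solution in $L^{d/(d-2)}$, that is, in $L^\infty$, and this does not follow from two derivatives in $L^2$.

There is no conflict with the classical theorem on $u_V$, since the other solutions do not belong to $L^2(0,T;H^1)$.

\item The mechanism behind (a) is as follows. Consider a pulse of stress with $L^1$ norm $S$, applied on a disc of radius $\ell$ during a time $\ell^2$. It drives a Stokes flow of energy comparable to $S^2$, whatever $\ell$ is. If the pulse has a suitable anisotropic shape, the Reynolds stress of this flow reinforces it, and the large scales feel a stress of strength $S+\kappa S^2$.

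A given stress of that strength can therefore be traded for a train of pulses of strength $S$, switched on one at a time. Concentrating the stress costs nothing in $L^1$. Repeating the trade gives strengths $S_n=O(1/n)$, and the successive flows have almost disjoint supports. The stress thus disappears, while the total energy spent, of order $\sum S_n^2$, stays finite.

\item The iteration on a stress error is that of convex integration (\cite{dls}, \cite{bv}). Replacing a force by finer impulses goes back to Shnirelman \cite{shn}. Building blocks that act one after another appear in \cite{bck}, and blocks governed by viscosity at the critical scale appear in \cite{cp} and \cite{cdp}. In convex integration the quadratic term normally cancels the whole stress at each step. Here the linear term carries almost all of it, and the quadratic term removes only a fraction of order $S$.

\item Statement (c) is obtained by a Baire category argument on the set of singular times. It uses Meyer's estimate \cite{meyer} and the regularity theorem of \cite{ess}, in the form given in \cite{gkp}. The energy argument in Lemma \ref{l8} is in the spirit of \cite{ss} and \cite{barker}.

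\item We do not treat domains with boundary or the class $L^\infty(0,T;L^{3,\infty})$. Nothing is claimed about general Leray--Hopf solutions in three dimensions.
\end{enumerate}

\section{Proofs of the Results}\label{s3}

The letter $c$ denotes absolute constants, and $c_q$ constants depending only on $q$. We begin with the estimates on Green potentials, listed in the order in which they are used. We set $Y:=L^1(\R^2)$ if $d=2$ and $Y:=L^{3/2,\infty}(\R^3)$ if $d=3$.

\begin{lemma}\label{l1}
\begin{description}
\item{(i)} On $\R^d$ we have, for $1\le p\le r\le\infty$,
\[
\|G(t)*f\|_r\le c\,t^{-\frac12-\frac d2(\frac1p-\frac1r)}\|f\|_p .
\]
Moreover, $\G$ is bounded from $L^\infty(0,T;L^p(D))$ into $C([0,T];L^p(D))$.
\item{(ii)} Let $d=2$, and let $F$ be a bounded field on $\R_+\times\R^2$ supported in $\{|z-z_0|\le r\}$, where $z_0=(t_0,x_0)$. Then
\begin{equation}\label{size}
|\G F(z)|\le c\,r^4(r+|z-z_0|)^{-3}\sup|F| .
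\end{equation}
\item{(iii)} If in addition $\iint F=0$, then for $t-t_0\ge4r^2$,
\begin{equation}\label{cancel}
|\G F(z)|\le c\,r\,|z-z_0|^{-4}\iint|F| .
\end{equation}
\item{(iv)} On $\R^d$ we have $\|\G F(t)\|_{d,\infty}\le c\sup_{s\le t}\|F(s)\|_Y$.
\end{description}
\end{lemma}

\proof Statement (i) follows from (\ref{oseen}) and Young's inequality. The continuity in time comes from that of translations in $L^1((-\infty,T)\times\R^d)$, a space which contains $G$.

For (ii) with $|z-z_0|\le2r$, use $\iint_{|z'|\le3r}|z'|^{-3}dz'\le cr$. For $|z-z_0|>2r$, use $|z-z'|\ge\frac12|z-z_0|$ on the support of $F$.

In (iii), the whole support of $F$ lies at times strictly less than $t$, so that
\[
\G F(z)=\iint\big(G(z-z')-G(z-z_0)\big)F(z')\,dz' .
\]
By (\ref{oseen}) and the mean-value theorem, the increment of $G$ is at most
\[
c\big(r|z-z_0|^{-4}+r^2|z-z_0|^{-5}\big)\le cr|z-z_0|^{-4}.
\]

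Statement (iv) is Meyer's estimate. Suppose the supremum equals $1$ and split the time integral at $t-s=A^2$. The part with $t-s<A^2$ has norm at most $cA$ in $Y$. Since $\|G(\sigma)*f\|_\infty\le c\sigma^{-3/2}\|f\|_Y$, the other part is bounded by $c/A$. Taking $A=2c/\lambda$ gives $|\{|\G F(t)|>\lambda\}|\le c(A/\lambda)^{d/2}\le c\lambda^{-d}$. \qed

By (i), the right-hand side of (\ref{mild}) is continuous in time with values in $L^d+L^{d/2}$. A mild solution is therefore weakly continuous in $L^d$. By the semigroup property it is also a mild solution on each $[a,T]$, with initial condition $u(a)$.

\begin{lemma}\label{l2}
Every mild solution is a weak solution. Every weak solution is mild after modification on a null set of times.
\end{lemma}

\proof If $\psi$ is a test field as in (\ref{weak}), then $\int_s^Te^{(t-s)\Delta}(\partial_t+\Delta)\psi(t)\,dt=-\psi(s)$. Together with Fubini's theorem, this turns (\ref{mild}) into (\ref{weak}).

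For the converse we argue as in \cite{sv} and \cite{fjr}. Let $A$ be a smooth antisymmetric matrix field with compact support, and put $\psi^t(s):=e^{(t-s)\Delta}\dv A$ for $s\le t$. This field is divergence-free and solves the backward heat equation. We insert it in (\ref{weak}), after cutting off $e^{(t-s)\Delta}A$ in space and time, and then remove the cut-offs. At every Lebesgue point $t$ of $u:[0,T]\to L^d$ we obtain
\[
\int_D\big(u(t)-e^{t\Delta}\varphi+\G(u\otimes u)(t)\big)\cdot\dv A\,dx=0 .
\]
The field in parentheses is thus curl-free and divergence-free, hence harmonic. On $\R^d$ it lies in $L^d+L^{d/2}$ and vanishes. On $\T^2$ it is constant, and test fields independent of $x$ show that the constant is zero. \qed

\noindent{\bf Proof of Statement (a) of Theorem \ref{t1}}
\medskip

We first construct a single pulse on $\R_+\times\R^2$. Let $M:=\operatorname{diag}(1,-1)$.

\begin{lemma}\label{l3}
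There is a bounded probability density $\chi$ on $\R^2$, compactly supported and even in each variable, such that the fields
\[
g(t,x):=\one_{[0,1)}(t)\chi(x)M,\qquad v:=\G g
\]
satisfy $|v(z)|\le c(1+|z|)^{-3}$ and
\[
\int_0^\infty\!\!\int_{\R^2}(v\otimes v)^\circ\,dx\,dt=-\kappa_\infty M\qquad\text{with }\kappa_\infty>0 .
\]
\end{lemma}

\proof The pointwise bound is (\ref{size}). The diagonal part of $(v\otimes v)^\circ$ is $\frac12(v_1^2-v_2^2)M$, and its off-diagonal entries equal $v_1v_2$. If $\chi$ is even in $x_2$, then $g$ is invariant under the reflection $x_2\mapsto-x_2$. Hence $v_1$ is even and $v_2$ is odd in $x_2$, and $v_1v_2$ has integral zero. It remains to make
\[
K(\chi):=\frac12\iint(v_2^2-v_1^2)
\]
positive.

Write $\xi=\rho(\cos\theta,\sin\theta)$ and $\xi^\perp=(-\xi_2,\xi_1)$. Since $\xi^\perp\cdot M\xi=-\rho^2\sin2\theta$, the Fourier transform of $v$ is
\[
\hat v(t,\xi)=-i\,a(t,\rho)\,\hat\chi(\xi)\sin(2\theta)\,\xi^\perp,\qquad
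a(t,\rho):=\int_0^{t\wedge1}e^{-(t-s)\rho^2}ds .
\]
Put $A(\rho):=\rho^2\int_0^\infty a(t,\rho)^2dt$. Young's inequality gives $0<A\le\frac12$. By Plancherel's theorem,
\[
K(\chi)=\frac1{8\pi^2}\int_{\R^2}A(\rho)\,|\hat\chi(\xi)|^2\sin^2(2\theta)\cos(2\theta)\,d\xi .
\]
In particular $K$ is a continuous quadratic form on $L^2(\R^2)$.

Consider the Gaussian density for which
\[
|\hat\chi(\xi)|^2=e^{-\xi_1^2-3\xi_2^2}=e^{-2\rho^2+\rho^2\cos2\theta}.
\]
The substitution $\theta\mapsto\theta+\pi/2$ shows that
\[
\int_0^{2\pi}\sin^2(2\theta)\cos(2\theta)\,e^{\rho^2\cos2\theta}d\theta
=\int_0^{2\pi}\sin^2(2\theta)\cos(2\theta)\sinh(\rho^2\cos2\theta)\,d\theta>0 .
\]
So $K>0$ for this Gaussian. By continuity, $K$ stays positive when we restrict the Gaussian to a large disc centred at the origin and normalize it. \qed

For $L\ge1$ let $V:=(v\otimes v)^\circ\one_{\{|z|\le L\}}$. The same reflection gives $\iint V=-\kappa M$, where $\kappa\to\kappa_\infty$ as $L\to\infty$. On $\{|z|>L\}$ we have $|v|^2\le c(L+|z|)^{-6}$. Hence
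\[
\|((v\otimes v)^\circ-V)(\tau)\|_1\le c_0(L^2+\tau)^{-2},\qquad\tau\ge0,
\]
with $c_0$ independent of $L$. We fix $L$ so large that $g$ is supported in $\{|z|\le L\}$ and $4c_0L^{-2}\le\kappa/8$. From now on $L$ and $\kappa>0$ are absolute constants.

For $0<S\le1$ we define the \emph{pulse} $\Pi$ and its effective strength $\Phi(S)$ by
\begin{equation}\label{pulse}
\Pi:=Sg-S^2V,\qquad\Phi(S):=S+\kappa S^2,\qquad\text{so that}\quad\iint\Pi=\Phi(S)M .
\end{equation}
We have $\G\Pi=Sv-S^2\G V$, and $|\G V|\le c(1+|z|)^{-3}$ by (\ref{size}). Therefore
\begin{equation}\label{gpi}
|\G\Pi(z)|\le cS(1+|z|)^{-3},
\end{equation}
and the field $E:=(\G\Pi\otimes\G\Pi)^\circ-S^2V$ satisfies
\begin{equation}\label{E}
\|E(\tau)\|_1\le c_0S^2(L^2+\tau)^{-2}+c_1S^3(1+\tau)^{-2}
\end{equation}
with an absolute constant $c_1$. We fix $S_*\in(0,1]$ such that $4c_1S_*\le\kappa/8$ and $\kappa S_*\le1$.

The next lemma serves to add functions with almost disjoint supports.

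\begin{lemma}\label{l4}
Let $1\le q\le2$.
\begin{description}
\item{(i)} If the $f_j$ have disjoint supports, then $\|\sum_jf_j\|_{2,q}^q\le\sum_j\|f_j\|_{2,q}^q$.
\item{(ii)} $\|f\|_{2,q}\le2\|f\|_1^{1/2}\|f\|_\infty^{1/2}$.
\item{(iii)} $\|f+w\|_{2,q}\le\big(\|f\|_{2,q}^q+\|w\|_{2,q}^q\big)^{1/q}+2(1+\|f\|_\infty)\|w\|_1^{1/2}$.
\end{description}
\end{lemma}

\proof Statement (i) follows from (\ref{lorentz}) and the subadditivity of $s\mapsto s^{q/2}$. Statement (ii) follows from (\ref{lorentz}) and Chebyshev's inequality. For (iii) let $B:=\{|w|>1\}$, so that $|B|\le\|w\|_1$. Write
\[
f+w=(f\one_{B^c}+w\one_B)+f\one_B+w\one_{B^c},
\]
and apply (i) to the first term and (ii) to the other two. \qed

We come to the main step. It replaces a stress of strength $S+\kappa S^2$ by a weaker one.

\begin{proposition}\label{p1}
Let $0<S\le S_*$ and $\eta>0$. Let $F$ be a bounded, symmetric, trace-free field with compact support in $[0,T]\times D$, such that $\tn{F}_1\le\Phi(S)$. Then there exist $w\in C([0,T];L^1\cap L^\infty(D))$ and a trace-free field $F'$ satisfying (R) such that
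\begin{gather}
w=\G(F'-F-w\otimes w),\label{step1}\\
\tn{F'}_1\le S+\tfrac12\kappa S^2,\label{step2}\\
\tn{w}_1\le\eta,\qquad\sup_{t\le T}\|w(t)\|_{2,q}\le c_qS\quad\text{for every }q\in(1,2].\label{step3}
\end{gather}
\end{proposition}

\proof Let $h>0$ be small, with $1/h$ an integer. In this proof $C$ denotes constants that may depend on $F$, $S$ and $T$, but not on $h$. We extend $F$ by zero for $t>T$.
\medskip

\noindent\emph{Step 1. Placing the pulses.} Divide $\R_+\times\R^2$ into the cells $[kh^2,(k+1)h^2)\times Q$, where $k\ge0$ and $Q$ is a square of the grid $h\mathbb{Z}^2$. The cells with a given $k$ form the \emph{layer} $k$. We label by $j$ the cells that meet the support of $F$, and write $F_j$ for the restriction of $F$ to the cell $j$.

If $D=\T^2$, all the choices below are made periodically, and the cells \emph{in $D$} are those lying over $[0,1)^2$. If $D=\R^2$, all labelled cells are said to be in $D$. In both cases a layer has at most $n_h\le Ch^{-2}$ labelled cells in $D$.

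The matrix $\iint F_j$ is symmetric and trace-free. We can therefore write
\[
\iint F_j=\Phi(S)\,\ell_j^2\,O_jMO_j^{\sf T},
\]
with $\ell_j\ge0$ and a rotation $O_j$. The boundedness of $F$ gives $\ell_j\le Ch^2$. The hypothesis $\tn{F}_1\le\Phi(S)$ gives
\begin{equation}\label{budget}
\sum_{j\text{ in }D,\text{ in layer }k}\ell_j^2\le h^2 .
\end{equation}

In the layer $k$, list the cells in $D$ with $\ell_j>0$ in the order of non-decreasing $\ell_j$. Assign to them, in this order, consecutive intervals $I_j=[t_j,t_j+\ell_j^2)$, the first of which starts at $kh^2$. By (\ref{budget}) these intervals lie in $[kh^2,(k+1)h^2)$. So the intervals of all the cells in $D$ are pairwise disjoint.

For a cell $j$ of the layer $k$, let $x_j$ be the centre of its square shifted by $(-1)^k(h/4,0)$, and put
\[
N_j:=[kh^2,(k+2)h^2)\times\{|x-x_j|<h/4\}.
\]
Each of these discs lies in its square. The sets $N_j$ are pairwise disjoint: over a given square, two layers of the same parity give disjoint time intervals, and two layers of opposite parity give disjoint discs.

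If $\ell_j>0$, put $z_j:=(t_j,x_j)$, $\tau_j:=(t-t_j)/\ell_j^2$ and $y_j:=O_j^{\sf T}(x-x_j)/\ell_j$, and define
\[
\Pi_j(t,x):=\ell_j^{-2}\,O_j\,\Pi(\tau_j,y_j)\,O_j^{\sf T}\quad\text{for }t\ge t_j,
\]
with $\Pi_j=0$ for $t<t_j$. Define $g_j$, $V_j$ and $E_j$ from $g$, $V$ and $E$ in the same way. If $\ell_j=0$, all these fields are zero. By (\ref{pulse}) and the invariance properties of $G$,
\begin{equation}\label{scale}
\iint\Pi_j=\iint F_j,\qquad\G\Pi_j(t,x)=\ell_j^{-1}O_j\,(\G\Pi)(\tau_j,y_j)\quad\text{for }t\ge t_j.
\end{equation}
We take $h$ so small that $L\ell_j<h/4$ for all $j$. Then $g_j$ and $V_j$ are supported in $N_j$.

We now define, on $[0,T]\times D$,
\[
w:=\G\Big(\sum_j\Pi_j-F\Big),\qquad F':=\sum_j\Pi_j+(w\otimes w)^\circ .
\]
There are finitely many cells in $D$, so $\sum_j\Pi_j-F$ is bounded and has compact support in $[0,T]\times D$. Hence $w\in C([0,T];L^1\cap L^\infty)$ by Lemma \ref{l1}(i), the field $F'$ satisfies (R), and (\ref{step1}) holds. To estimate $w$ and $F'$ we write
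\[
w=W+e,\qquad W:=\sum_j\one_{N_j}\G\Pi_j,\qquad e:=\sum_je_j,\qquad e_j:=\one_{N_j^c}\,\G\Pi_j-\G F_j .
\]

\noindent\emph{Step 2. The remainder $e$.} Let $j$ belong to the layer $k$. Then $e_j(t)=0$ for $t<kh^2$. For $t\ge kh^2$ put $r_k:=(t-kh^2)^{1/2}$. We claim that
\begin{equation}\label{ej}
|e_j(t,x)|\le
\begin{cases}
Ch^4(h+|x-x_j|)^{-3}&\text{if }r_k<6h,\\[1mm]
Ch^5(r_k+|x-x_j|)^{-4}&\text{if }r_k\ge6h.
\end{cases}
\end{equation}
Both $F_j$ and $\Pi_j$ are supported in $\{|z-z_0|\le3h\}$, where $z_0=(kh^2,x_j)$.

The first bound holds for $\G F_j$ by (\ref{size}). By (\ref{gpi}) and (\ref{scale}), $|\G\Pi_j(z)|\le cS\ell_j^2|z-z_j|^{-3}$. If $z\notin N_j$ and $t\ge t_j$, then $|z-z_j|\ge h/4$. Since $\ell_j^2\le Ch^4$, the first bound holds for $\one_{N_j^c}\G\Pi_j$ too.

If $r_k\ge6h$, then $z\notin N_j$ and $e_j=\G(\Pi_j-F_j)$. The field $\Pi_j-F_j$ has integral zero by (\ref{scale}), and $\iint|\Pi_j-F_j|\le Ch^4$. The second bound is thus (\ref{cancel}) with $r=3h$.

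For $r\ge h$ and $\alpha\in\{3,4\}$, summing over all the cells of one layer gives
\[
\sum_j(r+|x-x_j|)^{-\alpha}\le ch^{-2}r^{2-\alpha}.
\]
Likewise $n_h\int_{\R^2}(r+|x|)^{-\alpha}dx\le Ch^{-2}r^{2-\alpha}$, which gives the corresponding bound in $L^1$ when $D=\R^2$. On $\T^2$ the $L^1$ bound follows from the uniform one. At most $36$ layers satisfy $0\le r_k<6h$. Summing (\ref{ej}), we obtain for $t\le T$
\begin{equation}\label{e}
\|e(t)\|_\infty+\|e(t)\|_1\le Ch+C\sum_{k:\,r_k\ge6h}\frac{h^3}{t-kh^2}\le Ch\log\frac1h .
\end{equation}

\noindent\emph{Step 3. The principal part $W$.} Fix $t\in[kh^2,(k+1)h^2)$. Call a cell $j$ in $D$ \emph{active} if it belongs to the layer $k-1$ or $k$, with $\ell_j>0$ and $t_j\le t$. Only active cells contribute to $W(t)$ on $D$.

Number the active cells of one layer backwards in time, by $i=0,1,2,\dots$ Between the starting time $t_j$ of the $i$-th one and $t$ lie $i$ complete intervals. By our ordering, each has length at least $\ell_j^2$. Thus $\tau_j\ge i$, and for every non-increasing function $\omega\ge0$,
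\begin{equation}\label{count}
\sum_{j\text{ active}}\omega(\tau_j)\le2\sum_{i=0}^{n_h}\omega(i).
\end{equation}

On $\R^2$, the function $(a+|x|)^{-3}$ has norm $c_qa^{-2}$ in $L^{2,q}$ and norm $ca^{-1}$ in $L^1$. So (\ref{gpi}) and (\ref{scale}) give, for the norms over $\R^2$,
\[
\|\G\Pi_j(t)\|_{2,q}\le c_qS(1+\tau_j)^{-1},\qquad\|\G\Pi_j(t)\|_1\le cS\ell_j(1+\tau_j)^{-1/2}.
\]
The $N_j$ are disjoint, so Lemma \ref{l4}(i) and (\ref{count}) yield, for $q\in(1,2]$,
\begin{equation}\label{W}
\|W(t)\|_{2,q}^q\le c_qS^q\sum_{i\ge0}(1+i)^{-q}\le c_qS^q,\qquad
\|W(t)\|_1\le Ch^2n_h^{1/2}\le Ch .
\end{equation}
By Lemma \ref{l4}(ii) and (\ref{e}), $\|e(t)\|_{2,q}\le Ch\log(1/h)$ uniformly in $q$. Together with (\ref{W}), this proves (\ref{step3}) for small $h$.
\medskip

\noindent\emph{Step 4. The new stress.} The $N_j$ are disjoint and $V_j$ is supported in $N_j$. Hence $(W\otimes W)^\circ-S^2\sum_jV_j=\sum_j\one_{N_j}E_j$, and
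\[
F'=S\sum_jg_j+\sum_j\one_{N_j}E_j+(w\otimes w-W\otimes W)^\circ .
\]
We estimate the three terms in $L^1(D)$ at a fixed time.

We have $\|g_j(t)\|_1=\one_{I_j}(t)$ and the $I_j$ are disjoint, so the first term has norm at most $S$. Next, $\|E_j(t)\|_1=\|E(\tau_j)\|_1$. By (\ref{E}), (\ref{count}) and the choice of $L$ and $S_*$, the second term has norm at most
\[
2\sum_{i\ge0}\Big(\frac{c_0S^2}{(L^2+i)^2}+\frac{c_1S^3}{(1+i)^2}\Big)\le\frac{4c_0S^2}{L^2}+4c_1S^3\le\frac{\kappa S^2}4 .
\]
The third term has norm at most $(2\|W(t)\|_2+\|e(t)\|_2)\|e(t)\|_2\le Ch\log(1/h)$. This is less than $\kappa S^2/4$ for small $h$, and (\ref{step2}) follows. \qed

We can now prove Statement (a). We may assume that $\delta_0:=\tn{R}_1>0$ and $\varepsilon\le\delta_0^{1/2}$. Define $S_n\in(0,S_*]$ and $\delta_n$ recursively by
\begin{equation}\label{rec}
\Phi(S_n)=\min(\delta_n,\Phi(S_*)),\qquad\delta_{n+1}=\delta_n-\tfrac14\kappa S_n^2 .
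\end{equation}
Since $\delta_n\ge\Phi(S_n)>\kappa S_n^2$, all the $\delta_n$ are positive. Consequently
\begin{equation}\label{sum2}
\sum_{n\ge0}S_n^2\le4\delta_0/\kappa .
\end{equation}
In particular $S_n\to0$, so for large $n$ we have $S_n\le\delta_n=\Phi(S_n)\le2S_n$. For such $n$, $\delta_{n+1}\le\delta_n-\kappa\delta_n^2/16$, and hence $1/\delta_{n+1}\ge1/\delta_n+\kappa/16$. We conclude that
\begin{equation}\label{rate}
S_n\le\delta_n=O(1/n).
\end{equation}

We construct by induction mild solutions $u_n\in C([0,T];L^2)$ with initial condition $\varphi$ and trace-free stresses $R_n$ that satisfy (R) and $\tn{R_n}_1\le\delta_n$. We start from $u_0:=U$ and $R_0:=R^\circ$.

Given $(u_n,R_n)$, put $\vartheta:=\Phi(S_n)/\delta_n\in(0,1]$, so that $\tn{\vartheta R_n}_1\le\Phi(S_n)$. By (R) there is a bounded, symmetric, trace-free field $F$ with compact support such that
\[
\tn{F}_1\le\Phi(S_n),\qquad\tn{\vartheta R_n-F}_1\le\tfrac18\kappa S_n^2 .
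\]
Indeed, it suffices to take the trace-free part of a close approximation and to multiply it by a constant slightly smaller than one. Apply Proposition \ref{p1} to $F$ with $S=S_n$ and a parameter $\eta_n$ to be chosen, and call its output $w_n$ and $F'$. Set
\[
u_{n+1}:=u_n+w_n,\qquad R_{n+1}:=R_n-F+F'+(u_n\otimes w_n+w_n\otimes u_n)^\circ .
\]
Then $R_{n+1}$ satisfies (R). Adding (\ref{step1}) to the equation for $u_n$ shows that $u_{n+1}$ is a mild solution with stress $R_{n+1}$.

For every $\Lambda>0$, (\ref{step3}) gives
\[
\tn{u_n\otimes w_n}_1\le\Lambda\eta_n+cS_n\,\tn{u_n\one_{\{|u_n|>\Lambda\}}}_2 .
\]
The last norm tends to zero as $\Lambda\to\infty$, because $u_n([0,T])$ is compact in $L^2$. We can therefore choose $\eta_n$ so small that $2\tn{u_n\otimes w_n}_1\le\kappa S_n^2/8$, and also
\begin{equation}\label{eta}
\eta_n\le2^{-n-1}\varepsilon,\qquad2\Big(1+\sum_{m<n}\tn{w_m}_\infty\Big)\eta_n^{1/2}\le2^{-n-1}\varepsilon .
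\end{equation}
With this choice, (\ref{step2}) and (\ref{rec}) give
\[
\tn{R_{n+1}}_1\le(1-\vartheta)\delta_n+\tfrac18\kappa S_n^2+\big(S_n+\tfrac12\kappa S_n^2\big)+\tfrac18\kappa S_n^2=\delta_n-\tfrac14\kappa S_n^2=\delta_{n+1},
\]
and the induction is complete.

Let $q\in(1,2]$ and $a\le b$. Lemma \ref{l4}(iii), (\ref{step3}) and (\ref{eta}) give, by induction on $b$,
\begin{equation}\label{cauchy}
\sup_{t\le T}\Big\|\sum_{n=a}^bw_n(t)\Big\|_{2,q}\le c_q\Big(\sum_{n=a}^bS_n^q\Big)^{1/q}+2^{-a}\varepsilon .
\end{equation}
By (\ref{rate}), $\sum_nS_n^q<\infty$. So $\sum_nw_n$ converges in $C([0,T];L^{2,q})$ for every $q\in(1,2]$. By (\ref{eta}) it also converges in $C([0,T];L^1)$, with norm at most $\varepsilon$.

Put $u:=U+\sum_nw_n$. Then $u_n\to u$ in $C([0,T];L^2)$ and $\tn{R_n}_1\to0$. Hence $R_n-u_n\otimes u_n\to-u\otimes u$ in $L^\infty(0,T;L^1)$. By Lemma \ref{l1}(i) we may pass to the limit in (\ref{mild}), and $u$ is a mild solution with zero stress. Finally, (\ref{sum2}) and (\ref{cauchy}) with $q=2$ give $\tn{u-U}_2\le c\delta_0^{1/2}$. \qed

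\noindent{\bf Proof of Statement (b) of Theorem \ref{t1}}
\medskip

Let $\zeta\in C_c^\infty([0,T]\times D)$ be divergence-free, with $\zeta(0)=0$ and $\tn{\Delta\zeta}_1=1$. Put $y:=\partial_t\zeta-\Delta\zeta$. Since $y$ is divergence-free,
\[
\dv(\nabla y+\nabla y^{\sf T})=\Delta y=(\partial_t-\Delta)\Delta\zeta,
\]
so that $\Delta\zeta=\G(\nabla y+\nabla y^{\sf T})$. By Lemma \ref{l2}, $u_V$ is a mild solution. For each integer $m\ge1$, the field $U^m:=u_V+m\Delta\zeta$ is therefore a mild solution with initial condition $\varphi$ and with the symmetric stress
\[
m(\nabla y+\nabla y^{\sf T})+U^m\otimes U^m-u_V\otimes u_V\in C([0,T];L^1(D)).
\]
Statement (a) provides mild solutions $u^m\in C([0,T];L^2)$ with zero stress such that $\tn{u^m-U^m}_1\le1/3$. Since $\tn{u^m-u_V}_1\in[m-\frac13,m+\frac13]$, they are distinct from each other and from $u_V$. If $\varphi=0$, then $u_V=0$, and $u^m\in C([0,T];L^{2,q})$ for every $q\in(1,2]$. \qed

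\noindent{\bf Proof of Statement (c) of Theorem \ref{t1}}
\medskip

The space $X$ is separable and $C_c^\infty$ is dense in it. Its closed balls are convex, and closed in $L^d$ by Fatou's lemma, so they are weakly closed in $L^d$. Let $u\in L^\infty(0,T;X)$ be a mild solution. Since $u$ is weakly continuous in $L^d$, it follows that $\sup_{t\in[0,T]}\|u(t)\|_X<\infty$, and that $\{t:\|u(t)-f\|_X\le\eta\}$ is closed for all $f\in X$ and $\eta>0$.

We first recall Kato's construction \cite{kato}. Put $p:=d+1$ and
\[
\mathcal{N}_\tau(f):=\sup_{0<t\le\tau}t^{\frac1{2p}}\|f(t)\|_p .
\]
We have $\mathcal{N}_\tau(e^{t\Delta}\varphi)\le c\|\varphi\|_X$, and this quantity tends to zero with $\tau$, uniformly on compact subsets of $X$.

\begin{lemma}\label{l6}
There is $\eta_0>0$ with the following property. If $\varphi\in X$ is divergence-free and $\mathcal{N}_\tau(e^{t\Delta}\varphi)\le\eta\le\eta_0$, then there is a mild solution $\bar u\in C([0,\tau];X)$ such that
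\[
\mathcal{N}_\tau(\bar u)\le2\eta,\qquad\sup_{t\le\tau}\|\bar u(t)-e^{t\Delta}\varphi\|_X\le c\eta^2 .
\]
It is bounded on $[s,\tau]\times\R^d$ for every $s>0$.
\end{lemma}

\proof Lemma \ref{l1}(i) gives $\|G(t)*f\|_p\le ct^{-\frac12-\frac d{2p}}\|f\|_{p/2}$ and $\|G(t)*f\|_X\le ct^{-d/p}\|f\|_{p/2}$. For $d=2$ the second bound also uses $\|f\|_{2,1}\le c\|f\|_{3/2}^{3/4}\|f\|_\infty^{1/4}$. Hence
\[
\mathcal{N}_\tau(\G(f_1\otimes f_2))+\sup_{t\le\tau}\|\G(f_1\otimes f_2)(t)\|_X\le c\,\mathcal{N}_\tau(f_1)\,\mathcal{N}_\tau(f_2),
\]
and Picard's iteration converges as in \cite{kato}. Continuity at $t=0$ holds because $\mathcal{N}_{\tau'}(\bar u)\to0$ as $\tau'\to0$. Since $p>d$, finitely many applications of Lemma \ref{l1}(i) give boundedness for positive times. \qed

\begin{lemma}\label{l7}
There is $\eta_1>0$ with the following property. Let $u^1,u^2\in L^\infty(a,b;X)$ be mild solutions on $[a,b]$ with $u^1(a)=u^2(a)$. Suppose that, for some $\Lambda<\infty$,
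\begin{equation}\label{tame}
\|(|u^i(t)|-\Lambda)_+\|_X\le\eta_1\qquad\text{for all }t\in[a,b],\ i=1,2.
\end{equation}
Then $u^1=u^2$. In particular, mild solutions are unique in $C([a,b];X)$.
\end{lemma}

\proof Take $a=0$. The difference $w:=u^1-u^2$ satisfies $w=-\G(u^1\otimes w+w\otimes u^2)$. Split each $u^i$ into a part of norm at most $\eta_1$ in $X$ and a part bounded by $\Lambda$. For the former use Lemma \ref{l1}(iv) and H\"older's inequality $\|f_1f_2\|_Y\le c\|f_1\|_X\|f_2\|_{d,\infty}$. For the latter use $\|G(t)\|_1=ct^{-1/2}$. This gives
\[
\sup_{t\le\tau}\|w(t)\|_{d,\infty}\le c(\eta_1+\Lambda\tau^{1/2})\sup_{t\le\tau}\|w(t)\|_{d,\infty}<\infty .
\]
If $c\eta_1\le1/2$, then $w=0$ on an interval whose length depends only on $\Lambda$, and we iterate. Finally, (\ref{tame}) holds for some $\Lambda$ whenever the ranges of the $u^i$ are compact in $X$. \qed

The next lemma rules out singularities at the two ends of an interval of continuity. For $d=3$ we use the following theorem of \cite{gkp}, which extends \cite{ess}: \emph{if the maximal Kato solution $\bar u\in C([0,T^*);L^3(\R^3))$ with initial condition in $L^3(\R^3)$ is bounded in $L^3$ on $[0,T^*)$, then $T^*=\infty$.}

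\begin{lemma}\label{l8}
Let $u\in L^\infty(a,b;X)$ be a mild solution on $[a,b]$ which is continuous in $X$ on $(a,b)$. Then $u\in C([a,b];X)$.
\end{lemma}

\proof Take $a=0$. By Lemmas \ref{l6} and \ref{l7}, for each compact interval $J\subset(0,b)$ the field $u$ is bounded on $J\times\R^d$. Hence $u\otimes u\in L^\infty(J;L^2)$. Let $\bar u$ be the solution on $[0,\tau]$ given by Lemma \ref{l6} with initial condition $u(0)$, where $\tau<b$. By taking $\tau$ small we can make $\eta$ as small as we wish.

\emph{The case $d=2$.} On $J$ the field $u$ solves the Stokes system with initial value in $L^2$ and a stress in $L^\infty(J;L^2)$. So it satisfies the energy equality, in which the nonlinear term vanishes. This bounds $\int_J\|\nabla u\|_2^2\,dt$ independently of $J$. Thus $u$ is the variational solution on $[0,b]$, and for the same reason $\bar u$ is the variational solution on $[0,\tau]$. Hence $u=\bar u$ on $[0,\tau]$, and $u$ is continuous at $0$.

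The variational solution is bounded on $[b/2,b]\times\R^2$, so $u\otimes u\in L^\infty(b/2,b;L^1\cap L^\infty)$. Restarting (\ref{mild}) at $b/2$ and using Lemmas \ref{l1}(i) and \ref{l4}(ii), we obtain continuity at $b$.

\emph{The case $d=3$.} Continuity at $b$ follows from Lemma \ref{l7}, the theorem just quoted applied from the time $b/2$, and the weak continuity of $u$.

To treat the time $0$, put $w:=u-\bar u=\G(\bar u\otimes\bar u-u\otimes u)$. The stress is bounded in $L^{3/2}$, so Lemma \ref{l1}(i) gives a constant $C$ such that
\begin{equation}\label{decay}
\|w(t)\|_2^2\le Ct^{1/2},\qquad0<t\le\tau .
\end{equation}
On compact subintervals of $(0,\tau]$ the stress is also bounded in $L^2$, so $w$ satisfies the energy equality there. We have $u\otimes u-\bar u\otimes\bar u=w\otimes u+\bar u\otimes w$, and $\int w\otimes u:\nabla w\,dx=0$ because $u$ is bounded and divergence-free. By the Gagliardo--Nirenberg inequality,
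\[
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\|\bar u\|_4\|w\|_4\|\nabla w\|_2\le c\|\bar u\|_4\|w\|_2^{1/4}\|\nabla w\|_2^{7/4}.
\]
Young's inequality and $\mathcal{N}_\tau(\bar u)\le2\eta$ then give, for small $\eta$,
\[
\frac d{dt}\|w\|_2^2\le c\|\bar u\|_4^8\,\|w\|_2^2\le\frac{c\eta^8}t\|w\|_2^2\le\frac1{4t}\|w\|_2^2 .
\]
So $t^{-1/4}\|w(t)\|_2^2$ is non-increasing. By (\ref{decay}) it tends to zero as $t\to0$. Hence $w=0$ on $[0,\tau]$, and $u$ is continuous at $0$. \qed

We can now prove Statement (c). Let $\Sigma$ be the set of times that have no neighbourhood in $[0,T]$ on which $u$ is continuous in $X$. It is closed. Suppose that it is not empty.

Let $\eta>0$ be a small absolute constant, and let $(f_n)\subset C_c^\infty$ be dense in $X$. The closed sets $\{t\in\Sigma:\|u(t)-f_n\|_X\le\eta\}$ cover $\Sigma$. By Baire's theorem there are $f\in C_c^\infty$ and an open interval $I$ meeting $\Sigma$ such that
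\[
\|u(a)-f\|_X\le\eta\qquad\text{for all }a\in\Sigma\cap I .
\]
Shrinking $I$ around a point of $\Sigma$, we may assume that $\mathcal{N}_{|I|}(e^{t\Delta}f)\le\eta$.

For $a\in\Sigma\cap I$ we then have $\mathcal{N}_{|I|}(e^{t\Delta}u(a))\le c\eta$. If $\eta$ is small enough, Lemma \ref{l6} gives a mild solution $\bar u_a\in C([a,a+|I|];X)$ starting from $u(a)$, with
\[
\|\bar u_a(t)-e^{(t-a)\Delta}f\|_X\le c\eta\le\eta_1 .
\]
All the $\bar u_a$ thus satisfy (\ref{tame}) with the same constant $\Lambda=\|f\|_\infty$.

Fix $a_0\in\Sigma\cap I$. For $t\in I\cap[a_0,T]$, let $a$ be the largest element of $\Sigma\cap[a_0,t]$. If $a=t$, then $u(t)=\bar u_a(t)$ trivially. If $a<t$, then $u$ is continuous on $(a,t)$, hence on $[a,t]$ by Lemma \ref{l8}, and $u(t)=\bar u_a(t)$ by Lemma \ref{l7}. Consequently $u$ itself satisfies (\ref{tame}) on $I\cap[a_0,T]$. By Lemma \ref{l7} it coincides there with $\bar u_{a_0}$, which is continuous.

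It follows that $\Sigma\cap I$ has no point to the right of $a_0$. Since $a_0\in\Sigma\cap I$ was arbitrary, $\Sigma\cap I=\{a_0\}$. By Lemma \ref{l8}, $u$ is then continuous on $I\cap[0,T]$, which contradicts $a_0\in\Sigma$.

Hence $\Sigma$ is empty and $u\in C([0,T];X)$. Uniqueness now follows from Lemma \ref{l7}. \qed

\end{document}
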